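\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Unwrapping the Gaussian free field: denoising on the circle and sharpness of the reconstruction threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Suppose that a discrete Gaussian free field on an $n\times n$ grid is observed modulo $2\pi/T$. Garban and Sep\'ulveda showed that its macroscopic averages can all be recovered if $T<T_{\rm rec}^-$, and that none can be recovered if $T>T_{\rm rec}^+$. Whether the two thresholds coincide was left open. We prove that they do for free boundary conditions. Their common value $T_c$ is strictly larger than $2\sqrt\pi$, and recovery fails at $T_c$. Above $T_c$, every estimator misses asymptotically at least a fraction $4\pi/T^2$ of the variance of every macroscopic observable, so the error jumps at the threshold.

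For every $T<T_c$, with free or Dirichlet boundary conditions, we also construct a two-stage estimator whose errors have bounded variance and exponentially decaying correlations. It first denoises the samples by averaging on the unit circle, and then unwraps them.
\end{abstract}

\section{Introduction}
In phase unwrapping, a function is observed modulo $1$ and one wants to restore the missing integers. We study this problem for the standard model of a rough surface. Let $B_n=\{1,\dots,n\}^2$, with nearest neighbor edges $E_n$. We observe
\begin{equation}\label{eq:model}
\theta=\phi \bmod 1,\qquad \phi\in\R^{B_n}\ \text{ with density proportional to }\ \exp\Big(-\frac1{2t}\sum_{e\in E_n}(\nabla\phi(e))^2\Big).
\end{equation}
The boundary condition is \emph{free} unless stated otherwise, which means that $\phi$ is set to $0$ at one root vertex. In the \emph{Dirichlet} case it is set to $0$ on the boundary. Observing $\theta$ is the same as observing the standard Gaussian free field (GFF) modulo $2\pi/T$, where $T=2\pi\sqrt t$.

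We view the sites as the centers of the $n^2$ cells of $[0,1]^2$ and write $(f,g)_n=n^{-2}\sum_x f(x)g(x)$. A \emph{test function} is a Lipschitz function $f$ on $[0,1]^2$ with $\int f=0$. Garban and Sep\'ulveda \cite{GS} introduced the following two properties.
\begin{enumerate}
\item[(a)] There are estimators $F_n$ such that $(f,F_n(\theta)-\phi)_n\to0$ in probability for every test function $f$.
\item[(b)] For every test function $f\ne0$ and all estimators $F_n$, there is $\delta>0$ such that
\[\liminf_n\Pr\big(|(f,F_n(\theta)-\phi)_n|\ge\delta\big)>0.\]
\end{enumerate}
They proved, for smooth $f$, that (a) holds when $T<T^-_{\rm rec}$ and (b) holds when $T>T^+_{\rm rec}$, for some $0<T^-_{\rm rec}\le T^+_{\rm rec}<\infty$ \cite[Theorem 1.2]{GS}. Both proofs are perturbative, and they do not decide whether the two thresholds are equal.

Our starting point is the method of Fanuel and Tyagi \cite{FT} for noisy modulo samples of a Lipschitz function. They map the samples to the unit circle, average them locally, and unwrap the result. Gaussian noise only multiplies the mean of a point on the circle by a positive factor, so averaging removes it. The GFF fluctuates at every scale, and one round of averaging is not enough. We therefore average at all scales, each time subtracting a local estimate of the increments of $\phi$. The error of this estimate is asymptotically Gaussian, and it takes the place of the noise in \cite{FT}.

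\subsection{Sharpness of the reconstruction threshold}
For a test function $f$, let
\[
M_n(f)=\E\Var\big((f,\phi)_n\mid\theta\big),\qquad \|f\|_{-1}^2=\sup_{g\in C^1([0,1]^2)}\Big\{2\int fg-\int|\nabla g|^2\Big\}.
\]
Thus $M_n(f)$ is the least mean square error of any estimator. With no observation, this error would tend to $t\|f\|_{-1}^2$.

\begin{theorem}\label{thm:main}
There are $t_c\in(1/\pi,\infty)$ and a nondecreasing, right-continuous function $m$ with
\[
m(t)=0\quad\text{for }t<t_c,\qquad 1/\pi\le m(t)<t\quad\text{for }t\ge t_c,
\]
such that the following statements hold for every $t>0$ and every test function $f$.
\begin{enumerate}
\item[(i)] $m(t-)\|f\|_{-1}^2\le\liminf_n M_n(f)\le\limsup_n M_n(f)\le m(t)\|f\|_{-1}^2$.
\item[(ii)] $\liminf_n M_n(f)\ge m(t)\,|\int xf(x)\,dx|^2$.
\item[(iii)] If $m$ is continuous at $t$, the conditional law of $(f,\phi-\E[\phi\mid\theta])_n$ given $\theta$ converges weakly, in probability, to $\mathcal N(0,m(t)\|f\|_{-1}^2)$.
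\end{enumerate}
Property (a) holds if and only if $t<t_c$, and (b) holds for all $t>t_c$. Hence, for free boundary conditions, $T^-_{\rm rec}=T^+_{\rm rec}=2\pi\sqrt{t_c}>2\sqrt\pi$.
\end{theorem}

\subsection{Error bounds below the threshold}
Property (a) gives no rate and says nothing about single samples. Our second result shows that much more holds as soon as (a) does.

\begin{theorem}\label{thm:loc}
Let $t<t_c$, with free or Dirichlet boundary conditions. There is an estimator $\widehat\phi$, computed from $\theta$ and auxiliary randomness independent of $\phi$, such that
\[
\big|\E[\ip{f}{\widehat\phi-\phi}\ip{g}{\widehat\phi-\phi}]\big|\le C\sum_{x,y\in B_n}|f(x)||g(y)|e^{-|x-y|/C}.
\]
Here $C$ depends only on $t$, and $|x-y|$ is the distance in $\Z^2$. The vectors $f,g\in\R^{B_n}$ are arbitrary in the Dirichlet case and have zero sum in the free case.
\end{theorem}
In particular $\E\Var(\phi(x)\mid\theta)$ is bounded uniformly in $x$ and $n$, and macroscopic averages are recovered with mean square error $O(n^{-2})$. Such bounds were known for small $t$ \cite{GS}. We do not prove a matching impossibility result for the Dirichlet field; see Section~\ref{sec:future}.

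\subsection{Notation and outline of paper}
\paragraph{Notation.} Edges point right or up, and $\nabla^*$ is the adjoint of the discrete gradient $\nabla$. We write $\ip{\cdot}{\cdot}$ and $|\cdot|$ for the unnormalized Euclidean product and norm, $\|f\|_n^2=(f,f)_n$, and $\iota=\sqrt{-1}$. The restriction of $f$ to the sites, minus its discrete mean, is $f^\circ$. For $\xi\in\R^2$ we put $h_\xi(x)=\xi\cdot(x-(\frac12,\frac12))$, so that $\nabla h_\xi$ is the constant field $\xi/n$ on $E_n$.

\paragraph{Outline of paper.} Section~\ref{sec:res} defines $m$. Section~\ref{sec:den} analyzes the two-stage estimator, and shows that $m$ takes no value in $(0,1/\pi)$. Section~\ref{sec:lower} proves the lower bound and completes Theorem~\ref{thm:main}. Section~\ref{sec:disc} discusses related work. Four standard facts are collected in the appendix.

\section{The residual variance}\label{sec:res}
\subsection{Problem setup}
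We first restate the problem in terms of independent variables. Take a finite connected rooted graph with edge set $E$ and independent $\eta_e\sim\mathcal N(0,t_e)$. For $A\subseteq E$, let $\calF_A$ consist of the Borel events that depend on $\eta|_A$ and are invariant under $\eta\mapsto\eta+\nabla k$ for all integer-valued $k$. These $\sigma$-algebras increase with $A$. For $q\in\R^A$, set
\[\calE_A(q)=\E\Var(\ip q\eta\mid\calF_A).\]

\begin{lemma}\label{lem:edge}
Let $\phi$ vanish at the root and minimize $\sum_e(\eta_e-\nabla\phi(e))^2/t_e$, and let $\eta^\perp=\eta-\nabla\phi$. Then $\phi$ has density proportional to $\exp(-\sum_e(\nabla\phi(e))^2/2t_e)$, it is independent of $\eta^\perp$, and $\calF_E=\sigma(\phi\bmod1,\eta^\perp)$. Moreover,
\begin{equation}\label{eq:sub}
\E\Var(\ip{\nabla^*q}{\phi}\mid\phi\bmod1)=\calE_E(q)\le\sum_i\calE_{A_i}(q|_{A_i})
\end{equation}
for every partition $(A_i)$ of $E$.
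\end{lemma}
\begin{proof}
The field $\nabla\phi$ is the orthogonal projection of $\eta$ onto gradients, in the inner product that makes $\eta$ standard. This gives its law and the independence. Adding $\nabla k$ to $\eta$, with $k$ zero at the root, adds $k$ to $\phi$ and preserves $\eta^\perp$. This identifies $\calF_E$ and proves the equality. For the inequality, estimate $\ip q\eta$ by $\sum_i\E[\ip{q1_{A_i}}\eta\mid\calF_{A_i}]$. The errors of the summands are independent and centered.
\end{proof}

Now take $E=E_n$ and $t_e=t$, and write $\calF_n=\calF_{E_n}$ and $\calE_n=\calE_{E_n}$. By the symmetries of the square, $\calE_n(\nabla h_\xi)=m_n|\xi|^2$ for a number $m_n=m_n(t)$. On $B_\ell$, define the residual $r\in\R^2$ by
\[
\xi\cdot r=\ip\xi\eta-\E[\ip\xi\eta\mid\calF_\ell],
\]
where $\xi$ also denotes the constant field. It has mean zero and covariance $\ell^2m_\ell I$, and $\E|r|^4\le C\ell^4$.

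Explicitly, $\xi\cdot r$ is the mean of $-\ip{\xi}{\nabla k}$ under the law on integer gradients with weights $\exp(-|\eta+\nabla k|^2/2t)$. Hence $r$ is smooth in $(t,\eta)$, and $m_\ell$ is continuous in $t$. The derivative of $r$ in $\eta$ is a continuous function of $\phi\bmod 1$. Therefore $r$ has a finite Lipschitz constant $\Lambda_\ell$.

\begin{lemma}\label{lem:m}
The limit $m(t)=\lim_n m_n(t)$ exists. It is nondecreasing and upper semicontinuous, hence right-continuous, and $m(t)<t$.
\end{lemma}
\begin{proof}
Place $\lfloor n/\ell\rfloor^2$ disjoint translates of $B_\ell$, called \emph{blocks}, in a square array starting at the corner $(1,1)$. At most $n^2/\ell+2\ell n$ horizontal edges are not internal to a block. By \eqref{eq:sub},
\[m_n\le m_\ell+t/\ell+2t\ell/n.\]
So $m_n$ converges to $\inf_\ell(m_\ell+t/\ell)$, which is an infimum of continuous functions. Monotonicity follows from Fact~\ref{fact:mono}. Finally, the partition into single edges gives $m\le\E\Var(\eta_e\mid\eta_e\bmod1)$. This is less than $t$ because $\E[\eta_e\sin2\pi\eta_e]>0$.
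\end{proof}

\subsection{Local estimation of increments}
To $q_n\in\R^{E_n}$ associate the vector field that equals $n\,(q_n(x,x+e_1),q_n(x,x+e_2))$ on the cell of $x$, with missing edges counted as $0$. We call $(q_n)$ \emph{regular}, with limit $q$, if these fields converge to $q$ in $L^2([0,1]^2)$. For regular sequences, $\ip{p_n}{q_n}\to\int p\cdot q$. Throughout, $n$ may be restricted to a subsequence.

Fix powers of two $\ell=\ell_n\to\infty$ such that $\ell_n=o(n)$ and $\Lambda_{\ell_n}=o(n)$. Using the blocks $b$ of side $\ell$, each identified with its internal edges, define
\[
R_n(q)=\ip q\eta-\sum_b\E[\ip{q1_b}\eta\mid\calF_b].
\]
This is the residual of $\ip q\eta$ given the $\sigma$-algebra generated by the $\calF_b$. In particular,
\begin{equation}\label{eq:R}
\calE_n(q)\le\E R_n(q)^2\le t|q|^2,\qquad R_n(q)(\eta+\nabla k)=R_n(q)(\eta)+\ip{\nabla^*q}{k}.
\end{equation}

\begin{lemma}\label{lem:clt}
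If $(q_n)$ is regular with limit $q$, then $R_n(q_n)$ converges in law to $\mathcal N(0,m\int|q|^2)$, with convergence of variances.
\end{lemma}
\begin{proof}
By \eqref{eq:R} and approximation, we may assume that $q$ is continuous and $q_n$ is its \emph{block field}. This field equals $q(x_b)/n$ on the block $b$ with center $x_b$, and $0$ on all other edges. Then $R_n(q_n)=n^{-1}\sum_bq(x_b)\cdot r_b$, with independent copies $r_b$ of $r$. The variance is $m_\ell(\ell/n)^2\sum_b|q(x_b)|^2$, and the fourth moments of the summands add up to $O(\ell^2/n^2)$. Lyapunov's theorem applies.
\end{proof}
Combined with Fact~\ref{fact:cos}, this gives, for every test function $f$,
\begin{equation}\label{eq:upper}
\limsup_n M_n(f)\le m\|f\|_{-1}^2.
\end{equation}

\subsection{Conditional integration by parts}
Call a regular sequence $(p_n)$ with limit $p$ \emph{saturated} if $\calE_n(p_n)\to m\int|p|^2$. By the definition of $m$, the sequence $(\nabla h_\xi)$ is saturated. For a saturated sequence, Lemma~\ref{lem:clt} and Pythagoras' theorem give
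\begin{equation}\label{eq:X}
X_n:=\ip{p_n}\eta-\E[\ip{p_n}\eta\mid\calF_n]=R_n(p_n)+o(1)\quad\text{in }L^2 .
\end{equation}
The next lemma says that $X_n$ behaves like a Gaussian variable even after conditioning on the data.

\begin{lemma}\label{lem:ibp}
Let $(p_n)$ be saturated and let $(q_n^1),\dots,(q^d_n)$ be regular. Put $y_n=(\ip{q^i_n}\eta)_{i\le d}$ and $v=(\int p\cdot q^i)_{i\le d}$. If $\Phi:\R^d\to\mathbb C$ is $C^1$, and $\Phi$ and $\nabla\Phi$ have polynomial growth, then
\[
\E[X_n\Phi(y_n)-m\,\partial_v\Phi(y_n)\mid\calF_n]\to0\quad\text{in }L^2.
\]
\end{lemma}
\begin{proof}
All moments are bounded uniformly in $n$, so it suffices to test against $\calF_n$-measurable $W_n$ with $|W_n|\le1$. The vectors $y_n$ are Gaussian with a limit law $\gamma$, and $v$ lies in the support of $\gamma$. We can approximate $\Phi$ by linear combinations of real exponentials in the norm $\|\Phi\|_{L^2(\gamma)}+\|\partial_v\Phi\|_{L^2(\gamma)}$. So it is enough to show, for regular $(q_n)$, that
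\[
\E\Big[W_ne^{\ip{q_n}\eta}\Big(X_n-m\int p\cdot q\Big)\Big]\to0 .
\]
By approximation we may take $q_n$ to be a block field.

By the Cameron--Martin formula, this expectation equals
\[e^{t|q_n|^2/2}\,\E\Big[W_n(\eta+tq_n)\Big(X_n(\eta+tq_n)-m\int p\cdot q\Big)\Big].\]
The variable $W_n(\eta+tq_n)$ is again $\calF_n$-measurable, so it is orthogonal to $X_n(\eta)$. It remains to prove that
\[X_n(\eta+tq_n)-X_n(\eta)\to m\int p\cdot q\quad\text{in }L^1.\]
By Cauchy--Schwarz, an error that is small in $L^2$ stays small in $L^1$ after the shift. We may therefore replace $X_n$ by $R_n(p_n)$, and then assume that $p_n$ is a block field too. The difference becomes
\[
n^{-1}\sum_bp(x_b)\cdot\big(r_b(\eta+tq_n)-r_b(\eta)\big).
\]
The terms are independent, so its variance is $O(\Lambda_\ell^2/n^2)=o(1)$. Expanding the Cameron--Martin density on one block gives
\[
\E\,r_b(\eta+tq_n)=\E[r_b\ip{q_n1_b}\eta]+O(\ell|q_n1_b|^2)=\ell^2m_\ell\,q(x_b)/n+O(\ell^3/n^2).
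\]
Hence its mean tends to $m\int p\cdot q$.
\end{proof}

\section{Denoising and unwrapping via averaging on the circle}\label{sec:den}
Let $\rho$ be a real function on the sites whose sum is an integer. We say that a complex variable $Z=Z(\eta)$ has \emph{charge} $\rho$ if
\[
Z(\eta+\nabla k)=e^{2\pi\iota\ip\rho k}Z(\eta)\quad\text{for all integer-valued }k .
\]
Then $e^{2\pi\iota\ip\rho\phi}\,\overline Z$ can be computed from $(\theta,\eta^\perp)$. If $Z$ is close to $1$, this quantity is a denoised modulo sample of the average $\ip\rho\phi$. The observer can simulate $\eta^\perp$, since it is independent of $\phi$.

For a box $B$, let $\rho(B)$ be the uniform probability measure on its right column.

\subsection{Denoising across scales}
We will transport phases from many small boxes to one large box. The flows used for this avoid the small boxes, which makes the transport errors independent of the transported phases.

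\begin{lemma}\label{lem:flow}
There is an absolute constant $C$ such that the following holds for every large power of two $K$. For some $N\ge K^2/(C\log^2K)$ and every $n$, the box $B_{Kn}$ contains $N$ disjoint translates $B_S$ of $B_n$ by vectors in $n\Z^2$. For each of them there is a regular sequence $q^S_n\in\R^{E_{Kn}}$ that vanishes on the internal edges of all $N$ translates and satisfies
\[
\nabla^*q_n^S=\rho(B_{Kn})-\rho(B_S),\qquad\lim_n|q_n^S|^2\le\frac{\log K}{2\pi}+C .
\]
\end{lemma}
\begin{proof}
View the sites as cells of side $1/n$ in $[0,K]^2$. Take unit squares $S\subset[K/4,3K/4]^2$ with integer corners, on a grid of spacing $s=\lceil\log K\rceil$. Fix one of them, with center $x_S$.

We construct a Lipschitz stream function $\psi$, with values in $\R/\Z$, on $[0,K]^2$ minus the interior of $S$. On each of $\partial S$ and $\partial[0,K]^2$, it is required to be constant on three sides and to increase linearly by $1$ up the right side. These boundary values differ from $\psi_0=\arg(x-x_S)/2\pi$ by bounded real functions, with Lipschitz constants $O(1)$ and $O(1/K)$ respectively. Extend the two corrections radially, cut them off so that they vanish for $2\le|x-x_S|\le K/8$, and add them to $\psi_0$. The result satisfies
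\[
|\nabla\psi|\le C/|x-x_S|,\qquad\int|\nabla\psi|^2\le\frac{\log K}{2\pi}+C.
\]
In the disc of radius $2$ around the center of each other square $S'$, lift $\psi$ to $\R$ and replace it by $\psi(x_{S'})+\chi\cdot(\psi-\psi(x_{S'}))$. Here $\chi$ is a cutoff equal to $0$ on $S'$ and to $1$ on the circle. This adds at most $C\sum_{S'}|x_{S'}-x_S|^{-2}=O(s^{-2}\log K)$ to the energy.

On an edge not internal to $B_S$, let $q^S_n$ be the increment of $\psi$ along the common side of the two cells, with a consistent orientation. On edges internal to $B_S$ let it be $0$. The increments around a cell outside $S$ sum to zero, so the boundary values give the stated divergence, after a global choice of sign. By Rademacher's theorem and bounded convergence, the sequence is regular and $|q_n^S|^2\to\int|\nabla\psi|^2$.
\end{proof}

\begin{proposition}[Denoising]\label{prop:den}
Suppose $m<1/\pi$. There is $K$ such that, for all large powers $n$ of $K$, there is a variable $Z_n$ on $E_n$ with charge $\rho(B_n)$ and $\E Z_n=1$, and $\sup_n\E|Z_n|^2<\infty$. If $m=0$, then $Z_n\to1$ in $L^2$.
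\end{proposition}
\begin{proof}
Let $U_S=\exp(2\pi\iota R_{Kn}(q_n^S))$ and $\alpha_n=\min_S|\E U_S|$. By Lemmas~\ref{lem:clt} and~\ref{lem:flow},
\[
\lim_n\alpha_n\ge\exp\Big(-2\pi^2m\Big(\frac{\log K}{2\pi}+C\Big)\Big)\ge cK^{-\pi m}.
\]
Since $\pi m<1$, we can fix $K$ so that $N\alpha_n^2\ge2$ for all large $n$.

At a large initial scale $n$, let $Z_n$ be $e^{2\pi\iota\ip q\eta}$ divided by its mean, where $\nabla^*q=\rho(B_n)-\delta_o$ for a site $o$. It has charge $\rho(B_n)$ because $k(o)$ is an integer. Given $Z_n$, let $Z_S$ be its translate to $B_S$, and set
\[
Z_{Kn}=\frac1N\sum_SZ_S\,\frac{U_S}{\E U_S}.
\]
By \eqref{eq:R}, this has charge $\rho(B_{Kn})$.

For large $n$, the block side $\ell_{Kn}$ divides $n$. So the $U_S$ do not depend on the internal edges of the $N$ boxes. The $Z_S$ are therefore independent of each other and of the family $(U_S)$. It follows that $\E Z_{Kn}=1$ and
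\[
\E|Z_{Kn}-1|^2\le\frac{\E|Z_n-1|^2}{N\alpha_n^2}+\frac1{\alpha_n^2}-1 .
\]
This recursion keeps the variances bounded. If $m=0$, then $\alpha_n\to1$ and they tend to $0$.
\end{proof}

\subsection{Denoising is impossible when $m>0$}
Phases in two adjacent boxes would carry additional information on the slope of $\phi$. Saturation leaves no room for it.

\begin{lemma}\label{lem:nophase}
Suppose $m>0$. Let $j\ne0$ be an integer, and let $\rho_n$ be $\rho(B_n)$ or the uniform probability measure on $B_n$. Let $Z_n$ be variables on $E_n$ with charge $j\rho_n$, bounded in $L^2$. Then $\E Z_n\to0$. More generally, $\E[Z_n\Phi(y_n)]\to0$ for $\Phi$ and $y_n$ as in Lemma~\ref{lem:ibp}.
\end{lemma}
\begin{proof}
We prove the first claim for uniformly integrable $Z_n$. Truncating according to $|Z_n|$ preserves the charge, so we may assume $|Z_n|\le1$.

Work in $B_{2n}$, and let $Z_n'$ be the translate of $Z_n$ by $(n,0)$. Let $q_n$ be the unit flow along the straight path from $x$ to $x+(n,0)$, averaged over $x\sim\rho_n$. This sequence is regular, and $\ip{\nabla h_{e_1}}{q_n}=1/2$. With $y=\ip{q_n}\eta$, the variable $W=Z_n\overline{Z'_n}e^{2\pi\iota jy}$ has charge $0$, so it is $\calF_{2n}$-measurable. Apply Lemma~\ref{lem:ibp} to $\nabla h_{e_1}$ and $\Phi(y)=e^{-2\pi\iota jy}$, and test against $W$. Since $Z_n$ and $Z_n'$ are independent, we get
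\begin{equation}\label{eq:imag}
\E[Z_n\overline{Z'_n}X_{2n}]+\iota\pi jm\,|\E Z_n|^2\to0 .
\end{equation}
Let $X^{(1)}=X_n,X^{(2)},X^{(3)},X^{(4)}$ be the translates of $X_n$ to the four quadrants. Both $m_n$ and $m_{2n}$ tend to $m$, so Pythagoras' theorem gives $X_{2n}=\frac12\sum_iX^{(i)}+o(1)$ in $L^2$. By independence, the first term in \eqref{eq:imag} equals
\[\operatorname{Re}\big(\E[Z_nX_n]\,\overline{\E Z_n}\big)+o(1).\]
Taking imaginary parts shows that $\E Z_n\to0$.

For any regular $(q_n)$, the variables $Z_n(\eta+tq_n)$ have charge $j\rho_n$ and are bounded in $L^{3/2}$. By the first claim and the Cameron--Martin formula, $\E[Z_ne^{\ip{q_n}\eta}]\to0$. The second claim follows because exponentials span a dense subspace of $L^2(\gamma)$.
\end{proof}

\begin{corollary}[Gap]\label{cor:gap}
There is $t_c\in(1/\pi,\infty)$ such that $m=0$ on $(0,t_c)$ and $m\ge1/\pi$ on $[t_c,\infty)$.
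\end{corollary}
\begin{proof}
Proposition~\ref{prop:den} and Lemma~\ref{lem:nophase} contradict each other if $0<m<1/\pi$. Hence $\{m=0\}=\{m<1/\pi\}$. By Lemma~\ref{lem:m}, this set is an open interval containing $(0,1/\pi]$. It is bounded, because (a) holds on it by \eqref{eq:upper}, while (a) fails for large $t$ by \cite[Theorem 1.2]{GS}.
\end{proof}

\subsection{Unwrapping the denoised samples}
\begin{proof}[Proof of Theorem~\ref{thm:loc}]
Here $m=0$. Let $L$ be a large power of $K$, chosen below in terms of $t$ alone. We may assume $n\ge3L$, since otherwise $\widehat\phi=0$ works. The blocks $b$ of side $L$ form a coarse square grid. Let $b(x)$ be a block nearest to the site $x$. We call a quantity \emph{observable} if it is a function of $(\theta,\eta^\perp)$.

For the Dirichlet case, embed the box in a larger one whose side is a multiple of $L$, away from its outer ring of blocks. By the Markov property, the free field on the larger box is the Dirichlet field plus an independent field, which the observer simulates. We are then in the free case, with $\phi$ also known on the outer ring.

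\paragraph{First stage.} Let $Z_b$ be the translate to $b$ of $Z_L$ from Proposition~\ref{prop:den}. Where it vanishes, replace it by a unimodular variable on $b$ with the same charge. Write $Z_b/|Z_b|=e^{2\pi\iota w_b}$ with $w_b\in[-\frac12,\frac12)$, and put
\[u_b=\ip{\rho(b)}\phi-w_b.\]
Then $u_b\bmod1$ is observable, and $w_b\to0$ in probability as $L\to\infty$.

For a coarse edge $e=(b,b')$, take a $2\times2$ group of blocks containing it. In this box choose a flow $q$ with $\nabla^*q=\rho(b')-\rho(b)$ that is regular as $L\to\infty$. For instance, move the mass along straight lines, passing through the uniform measures on $b$ and $b'$. Let $r_e$ be the residual of $\ip q\eta$ given the $\sigma$-algebra $\calF$ of this box. By \eqref{eq:R} and Lemma~\ref{lem:clt}, $r_e\to0$ in $L^2$. The quantity
\[\ip{\rho(b')-\rho(b)}\phi-r_e=\nabla u(e)+w_{b'}-w_b-r_e\]
is observable. Rounding it to the known coset $\nabla u(e)+\Z$, we observe
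\[
\nabla u(e)+z_e,\qquad z_e=\lfloor w_{b'}-w_b-r_e+\tfrac12\rfloor.
\]
Each $z_e$ depends only on $\eta$ within distance $O(L)$. It tends to $0$ in probability, and its exponential moments are bounded in $L$ because $\ip q\eta$ is Gaussian with bounded variance. Hence $\E e^{\lambda|z_e|}\to1$ for every $\lambda$, uniformly in $e$.

\paragraph{Second stage.} Among all $\widehat u\equiv u\pmod1$, minimize the $\ell_1$ norm of the vector $\nabla\widehat u-(\nabla u+z)$. Break ties by the lexicographic order on this vector. In the Dirichlet case, require also that $\widehat u=u$ on the outer ring. Then $d=\widehat u-u$ is integer-valued, and $\nabla d$ is a function of $z$.

Choose flows $q_x$ of bounded norm, supported within distance $O(L)$ of $x$, with $\nabla^*q_x=\delta_x-\rho(b(x))$. Set $\widehat\phi(x)=\widehat u_{b(x)}-\ip{q_x}{\eta^\perp}$. The error is
\begin{equation}\label{eq:err}
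\varepsilon(x)=\widehat\phi(x)-\phi(x)=d_{b(x)}-w_{b(x)}-\ip{q_x}\eta .
\end{equation}

\paragraph{Stability of the error.} Group the edges according to the block $b(x)$ of their tail $x$. Resample $\eta$ in the group of one block $c$, and mark the resulting variables by primes. Call two coarse edges adjacent if they border a common plaquette. Let $\calC$ be a connected component of the union of the supports of $z,z',\nabla d,\nabla d'$, and put $\sigma(\calC)=\sum_{e\in\calC}(|z_e|+|z'_e|)$.

The field $1_\calC\nabla d$ sums to zero around every plaquette. It is therefore the gradient of an integer function $d_\calC$, which can be taken to vanish on the ring in the Dirichlet case. Comparing $d$ with $d-d_\calC$ gives $\sum_\calC|\nabla d-z|\le\sum_\calC|z|$. The same holds for $d'$. Hence
\begin{equation}\label{eq:cluster}
\sum_\calC(|\nabla d|+|\nabla d'|)\le2\sigma(\calC),\qquad|\calC|\le3\sigma(\calC).
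\end{equation}

At most $C_0^s$ connected sets of $s$ edges contain a given edge. The $z_e$ split into a bounded number of classes of independent variables. So for any $\lambda$, H\"older's inequality gives $\E e^{\lambda\sigma(A)}\le2^{|A|}$ for all fixed sets $A$, once $L$ is large. By \eqref{eq:cluster}, the component of a given edge satisfies
\[
\Pr(\sigma(\calC)\ge a)\le\sum_{s\ge1}(2C_0)^se^{-\lambda\max(a,s/3)}\le Ce^{-a}\qquad(a>0)
\]
for a large absolute constant $\lambda$. This fixes $L$.

If $z=z'$ on $\calC$, then $\nabla d=\nabla d'$ on $\calC$. Otherwise, exchanging $d_\calC$ and $d'_\calC$ would improve one of the two minimizers, in norm or in lexicographic order. So $\nabla(d-d')$ is supported on the boundedly many components that meet a fixed neighborhood of $c$. Let $\Sigma$ be the sum of $\sigma(\calC)$ over these components. It has an exponential tail.

By \eqref{eq:cluster}, $\nabla(d-d')$ has $\ell_1$ norm at most $2\Sigma$, and it vanishes outside a square centered at $c$ of radius $C(1+\Sigma)$. The part of the grid outside this square is connected, and it meets the outer ring unless it is empty. Thus, up to an additive constant that is zero in the Dirichlet case, $d-d'$ is supported in the square and bounded by $2\Sigma$. The other terms of \eqref{eq:err} are local. For $f$ as in the theorem we obtain
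\[
\|\ip f{\varepsilon-\varepsilon'}\|_{L^2}\le C\sum_x|f(x)|e^{-\operatorname{dist}(x,c)/C}.
\]

Finally, replace $\widehat\phi$ by its odd part under a sign change of all its inputs. The new error $(\varepsilon(\eta)-\varepsilon(-\eta))/2$ is centered and satisfies the same bound. Fact~\ref{fact:es} and a sum over $c$ complete the proof.
\end{proof}

\section{Lower bound above the threshold}\label{sec:lower}
So far, $m>0$ only tells us that the overall slope of $\phi$ is uncertain. To pass from slopes to all test functions we use the circle once more. The map $h\mapsto e^{\iota h}$ is a contraction, and a correlation inequality will turn this into a comparison between linear functions and Fourier modes.

\subsection{Adding a mass}
Fix $V>0$. Add a new root to $B_n$, joined to every site by an edge of variance $n^2/V$. The field of Lemma~\ref{lem:edge} then has density proportional to $e^{-Q(\phi)/2}$, where
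\[Q(\phi)=|\nabla\phi|^2/t+V\|\phi\|_n^2.\]
For this field, define the quadratic forms
\[
M_{n,V}(g)=\E\Var((g,\phi)_n\mid\phi\bmod1),\qquad J_{n,V}(g)=V\|g\|_n^2-V^2M_{n,V}(g).
\]
We use the same letters for the associated bilinear forms. Since $\Var(g,\phi)_n\le\|g\|_n^2/V$, we have $0\le J_{n,V}(g)\le V\|g\|_n^2$.

Let $f$ be a test function and let $q_n^f$ be the flow in Fact~\ref{fact:cos}. Extend it by the value $n^{-2}(Vg-f^\circ)(x)$ on the edge from the root to $x$. Then \eqref{eq:sub} gives
\[V^2M_{n,V}(g)\le\calE_n(q_n^f)+\|Vg-f^\circ\|_n^2/V.\]
Expanding the square, we find for continuous $g$ that
\begin{equation}\label{eq:dual}
M_n(f)+J_{n,V}(g)\ge2\int fg-\frac1V\int f^2-o(1).
\end{equation}
So we need upper bounds on $J_{n,V}$ that do not depend on $V$.

\subsection{Affine functions}
\begin{lemma}\label{lem:affine}
Suppose $m$ is positive and continuous at $t$. For all $V>0$ and $\xi\in\R^2$,
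\[
J_{n,V}(1)\to0,\qquad\limsup_nJ_{n,V}(h_\xi)\le|\xi|^2/m(t).
\]
\end{lemma}
\begin{proof}
Fix $t'<t$ with $m'=m(t')>0$, and write $h=h_\xi$.

\paragraph{Reduction to finitely many modes.} Choose $D$ with $4D^2(1/t'-1/t)\ge V$. Let $g_1,\dots,g_d$ be the normalized nonconstant cosines of Fact~\ref{fact:cos} with both frequencies at most $D$. The eigenvalue bound in that fact gives
\[
Q(\phi)\le Q'(\phi):=|\nabla\phi|^2/t'+V(1,\phi)_n^2+V\sum_i(g_i,\phi)_n^2 .
\]
By Fact~\ref{fact:mono}, $M_{n,V}\ge M'$, where $M'$ is the corresponding form for $Q'$.

We realize the field with precision $Q'$ as $\phi=\phi^\circ+a$. Here $\phi^\circ$ is the free field with its mean subtracted, built from edge noise $\eta$ of variance $t'$, and $a\sim\mathcal N(0,1/V)$ is independent. The joint law is weighted by
\[
G=\exp\Big(-\frac V2\sum_iy_i^2\Big),\qquad y_i=(g_i,\phi^\circ)_n=\ip{q_n^{g_i}}\eta .
\]
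Write $\E'[\,\cdot\,]=\E[G\,\cdot\,]/\E G$, and note that $\E G$ has a positive limit. Let $X_n$ be as in \eqref{eq:X} for $p_n=\nabla h$, and put
\[
S=X_n/m'+V\sum_iv_iy_i,\qquad v_i=\int g_ih.
\]
Then $GS=(X_nG-m'\partial_vG)/m'$, so $\E[GS\mid\calF_n]\to0$ in $L^2$ by Lemma~\ref{lem:ibp}.

\paragraph{The data do not predict $a$ or $S$.} Let $\theta=\phi\bmod1$. We claim that $\E'[a\mid\theta]$ and $\E'[S\mid\theta]$ tend to $0$ in $L^2$. As fourth moments are bounded, it suffices to test against functions $W$ of $\theta$ with $|W|\le1$.

Such a $W$ is a function of $\nabla\phi^\circ\bmod1$ and of $(\phi^\circ(o)+a)\bmod1$, for a fixed site $o$. Let $W_j$ be its Fourier coefficients in the second variable. They are $\calF_n$-measurable and bounded by $1$. Integrating out $a$ gives
\[
\E[WGS]=\sum_{j\in\Z}\E[e^{2\pi\iota ja}]\;\E[W_je^{2\pi\iota j\phi^\circ(o)}GS],
\]
and the series converges uniformly in $n$. The term $j=0$ tends to $0$, as we just saw.

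For $j\neq0$, the variable $W_je^{2\pi\iota j\phi^\circ(o)}$ has charge $-j$ times the uniform probability measure on $B_n$. So does its product with $\E[\ip{\nabla h}\eta\mid\calF_n]$. After inserting the definition of $X_n$, Lemma~\ref{lem:nophase} shows that these terms tend to $0$ too. The same expansion applies to $\E[WGa]$, with coefficients $\E[ae^{2\pi\iota ja}]$, of which the one at $j=0$ vanishes. This proves the claim.

\paragraph{Conclusion.} Since $(1,\phi)_n=a$, the claim gives $M'(1)\to1/V$. Hence $J_{n,V}(1)\to0$.

Next, apply Lemma~\ref{lem:ibp} with $\Phi$ equal to $G$ times a linear function. It gives
\[
\E'[Sy_i]\to v_i,\qquad\E'[S\,(h,\phi)_n]\to\int h^2,\qquad\E'[S\ip{\nabla h}\eta]\to|\xi|^2 .
\]
The last limit and $\E[GS\mid\calF_n]\to0$ imply that $\E'[SX_n]\to|\xi|^2$. So, by Bessel's inequality,
\[\lim_n\E'S^2=|\xi|^2/m'+V|v|^2\le|\xi|^2/m'+V\int h^2.\]
Let $Y=V(h,\phi-\E'[\phi\mid\theta])_n$. By the claim, $\E'[YS]\to V\int h^2$. Therefore
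\[
V^2M'(h)=\E'Y^2\ge2\E'[YS]-\E'S^2\ge V\int h^2-|\xi|^2/m'-o(1).
\]
This shows that $\limsup_nJ_{n,V}(h)\le|\xi|^2/m'$. Now let $t'\uparrow t$.
\end{proof}

\subsection{From affine functions to Fourier modes}
\begin{lemma}\label{lem:fourier}
Under the assumptions of Lemma~\ref{lem:affine},
\[\limsup_n\big(J_{n,V}(\cos h_\xi)+J_{n,V}(\sin h_\xi)\big)\le|\xi|^2/m(t).\]
\end{lemma}
\begin{proof}
We drop the indices. By Fact~\ref{fact:fkg}, the matrix of $M$ has nonnegative entries. Summing the inequality $\cos(h(x)-h(y))\ge1-\frac12(h(x)-h(y))^2$ against these entries gives
\[M(\cos h)+M(\sin h)\ge M(1)-M(h^2,1)+M(h).\]
Equivalently,
\[J(\cos h)+J(\sin h)\le J(1)-J(h^2,1)+J(h).\]
Since $J$ is positive semidefinite, $J(h^2,1)^2\le V\|h^2\|_n^2\,J(1)$. The result follows from Lemma~\ref{lem:affine}.
\end{proof}

\subsection{Main result: Putting it together}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
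The properties of $m$ and $t_c$ are in Lemma~\ref{lem:m} and Corollary~\ref{cor:gap}.

(i) The upper bound is \eqref{eq:upper}. By Fact~\ref{fact:mono}, $M_n(f)$ is nondecreasing in $t$. Continuity points of $m$ are dense, so it suffices to prove the lower bound when $m$ is positive and continuous at $t$.

Let $H$ be the span of $\cos h_\xi$ and $\sin h_\xi$ over a finite set of vectors $\xi$. Take a subsequence along which $M_n(f)$ tends to its lower limit, and $J_{n,V}$ converges on $H$ for every integer $V\ge1$. By Lemma~\ref{lem:fourier}, the limiting forms are bounded uniformly in $V$. Let $J$ be one of their limit points as $V\to\infty$. Applying \eqref{eq:dual} and \eqref{eq:upper} to arbitrary test functions $f'$, we get
\[
J(g)\ge\sup_{f'}\Big\{2\int f'g-m\|f'\|_{-1}^2\Big\}=\frac1m\int|\nabla g|^2\qquad(g\in H).
\]
Thus the form $J(g)-m^{-1}\int|\nabla g|^2$ is positive semidefinite on $H$. Since $|\nabla\cos h_\xi|^2+|\nabla\sin h_\xi|^2=|\xi|^2$, Lemma~\ref{lem:fourier} shows that it vanishes on a spanning set. It is therefore zero. Now \eqref{eq:dual} gives
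\[
\liminf_nM_n(f)\ge2\int fg-\frac1m\int|\nabla g|^2
\]
for every trigonometric polynomial $g$. These are dense in $H^1([0,1]^2)$, so the supremum of the right side is $m\|f\|_{-1}^2$.

(ii) Assume $m>0$, and take $X_n$ from \eqref{eq:X} with $p_n=\nabla h_\xi$ and $|\xi|=1$. Then $\E[X_n\mid\calF_n]=0$ and $\E X_n^2\to m$. By \eqref{eq:X} and Lemma~\ref{lem:clt},
\[\E[X_n\ip{q_n^f}\eta]=\E[R_n(\nabla h_\xi)R_n(q_n^f)]+o(1)\to m\int fh_\xi.\]
Cauchy--Schwarz gives $\liminf_nM_n(f)\ge m(\int fh_\xi)^2$. Optimize over $\xi$.

(iii) By (i), the sequence $(q_n^f)$ is saturated. Let $X_n$ be its residual, and put $s^2=m\|f\|_{-1}^2$ and $\chi_n(\lambda)=\E[e^{\iota\lambda X_n}\mid\theta]$. Apply Lemma~\ref{lem:ibp} with $y_n=\ip{q_n^f}\eta$ and $\Phi(y)=e^{\iota\lambda y}$, and multiply by $e^{-\iota\lambda\E[y_n\mid\theta]}$. This gives $\chi_n'(\lambda)+\lambda s^2\chi_n(\lambda)\to0$ in $L^2$, with bounds that are locally uniform in $\lambda$. Integrating from $\chi_n(0)=1$ yields $\chi_n(\lambda)\to e^{-\lambda^2s^2/2}$ in $L^2$.

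It remains to deduce (a) and (b). For $t<t_c$, the estimator $\E[\phi\mid\theta]$ satisfies (a) by (i). Now suppose that $\liminf_nM_n(f)>0$. Let $\phi'$ be a copy of $\phi$, conditionally independent given $\theta$. The variable $(f,\phi-\phi')_n$ has second moment $2M_n(f)$ and a bounded fourth moment. By the Paley--Zygmund inequality, there is $\delta>0$ such that its modulus exceeds $2\delta$ with probability at least $2\delta$ for all large $n$. Any function of $\theta$ then misses $(f,\phi)_n$ by at least $\delta$ with probability at least $\delta$. For $t>t_c$ this applies to every $f\ne0$ by (i), which is (b). For $t=t_c$ it applies to $f=h_{e_1}$ by (ii), so (a) fails.
\end{proof}

\section{Discussion}\label{sec:disc}
\subsection{Related work}
\begin{enumerate}
\item Garban and Sep\'ulveda \cite{GS} identified the conditional law of $\phi$ as an integer-valued GFF with random shifts. They treated small $t$ by an annealed Peierls argument, and large $t$ by extending the theorem of Fr\"ohlich and Spencer \cite{FS}. We use their results only to know that $t_c<\infty$.

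\item Aru and Junnila \cite{AJ} showed that the continuum GFF is determined by its imaginary chaos. With \cite[Proposition 6.1]{GS}, this gives macroscopic recovery on the lattice in the range where that chaos exists, which is $T<2\sqrt\pi$. It gives no rate and no pointwise bound. Theorem~\ref{thm:loc} gives both, on a strictly larger range.

\item For height functions without random shifts, Lammers \cite{Lam} proved a dichotomy with a gap in the effective temperature. The preprint \cite{OAI} obtains Gaussian limits for the discrete Gaussian model throughout its rough phase, with the exact critical effective temperature. Dario, van Engelenburg and Garban \cite{DEG} study delocalization under disorder in the couplings. In our problem the disorder is in the shifts, and its law is tied to the field. The bound $m\ge1/\pi$ is the analogue here of the universal jump predicted by Nelson and Kosterlitz \cite{NK}.

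\item Denoising on the circle before unwrapping is due to Cucuringu and Tyagi \cite{CT}, and the local averaging version that we iterate is due to Fanuel and Tyagi \cite{FT}. The recursion in Proposition~\ref{prop:den} is of Kesten--Stigum type \cite{KS}, and multiscale estimators for synchronization on grids appear in \cite{AMMSS}. Deducing locality from the convergence of a subadditive quantity is a standard idea in homogenization \cite{AKM}. Our second stage is Costantini's $\ell_1$ unwrapping \cite{Cos}, and its cluster analysis follows that of minimum weight decoding \cite{DKLP}.
\end{enumerate}

\subsection{Future directions}\label{sec:future}
For the Dirichlet field we prove recovery for all $t<t_c$, but not its failure for all $t>t_c$. The mass in Section~\ref{sec:lower} reveals the field only at a macroscopic resolution. One would have to show that exact boundary values carry no further information about the bulk. Also, the lower bound of order $\log n$ on the pointwise error, proved in \cite{GS} for large $t$, is not extended here down to $t_c$. Finally, we expect that $m(t_c)=1/\pi$ and that $m$ has no other discontinuity, but we prove neither.

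\appendix
\section{Technical results}
\begin{fact}\label{fact:mono}
For a centered Gaussian vector $\phi$, the quantity $\E\Var(\ip f\phi\mid\phi\bmod1)$ is nondecreasing in the covariance matrix, in the positive semidefinite order.
\end{fact}
\begin{proof}
Write the vector with larger covariance as $\phi+\zeta$, with $\zeta$ independent of $\phi$, and condition on $\zeta$ as well.
\end{proof}

\begin{fact}\label{fact:cos}
The cosines $\cos(\pi ax_1)\cos(\pi bx_2)$, $0\le a,b<n$, form an orthogonal eigenbasis of $\nabla^*\nabla$ on $B_n$, with eigenvalues
\[4\sin^2(\pi a/2n)+4\sin^2(\pi b/2n)\ge4(a^2+b^2)/n^2.\]
For a test function $f$, let $q_n^f$ be the gradient field with $\nabla^*q_n^f=n^{-2}f^\circ$. Then $(q_n^f)$ is regular and $|q^f_n|^2\to\|f\|_{-1}^2$. Moreover, $\ip{q_n^f}\eta=(f^\circ,\phi)_n=(f,\phi)_n+o(1)$ in $L^2$.
\end{fact}
\begin{proof}
The eigenvalues are a direct computation, and they give the claims on $q_n^f$ for finite cosine sums. They also give $|q_n^f|\le\|f\|_n/2$, so the general case follows by approximation in $L^2$. For the last claim, $\eta^\perp$ is orthogonal to gradients, the discrete mean of $f$ is $O(1/n)$, and $\Var\phi(x)\le2tn$.
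\end{proof}

\begin{fact}[\cite{FKG}]\label{fact:fkg}
Let $Q$ be a positive definite quadratic form whose matrix has nonpositive off-diagonal entries. Under the law on $\theta+\Z^{B_n}$ with weights $e^{-Q(\phi)/2}$, any two coordinates have nonnegative covariance.
\end{fact}
\begin{proof}
The weights are log-supermodular. Apply the FKG inequality on a finite product of intervals and pass to the limit.
\end{proof}

\begin{fact}\label{fact:es}
Let $F,G\in L^2$ be functions of independent variables indexed by $c$, and let $F^{(c)},G^{(c)}$ be obtained by resampling the variable $c$. Then
\[|\Cov(F,G)|\le\sum_c\|F-F^{(c)}\|_{L^2}\|G-G^{(c)}\|_{L^2}.\]
\end{fact}
\begin{proof}
Reveal the variables one at a time. The martingale increments of $F$ and $G$ at step $c$ are conditional expectations of $F-F^{(c)}$ and $G-G^{(c)}$. Use orthogonality of the increments and Cauchy--Schwarz.
\end{proof}
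\end{document}
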